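\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{theo}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}
\newtheorem{rema}[lem]{Remark}
\newtheorem{exam}[lem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cd}{\operatorname{cd}}

\begin{document}
\title{Controlled connectivity of Lie foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a simply connected Lie group with maximal compact subgroup $K$. We use controlled connectivity over $G/K$ to study Haefliger's question whether every compactly generated dense subgroup of $G$ is the holonomy group of a Lie foliation on a closed manifold. The answer is negative: a product of two free groups in $\R^2\times\SU(2)\times\SU(2)$ is a counterexample. If $\dim G/K\leq 1$ the answer is positive. If $\dim G/K\geq 2$ and $G$ has a compactly generated dense subgroup at all, the answer becomes negative after multiplying $G$ by a suitable compact group. A subgroup of type $F$ which is controlled connected in all degrees is always a holonomy group, and no fixed finite degree suffices for all $G$.

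\medskip\noindent
{\bf AMS Classification}\quad 57R30; 20F65, 22E40\\
{\bf Keywords}\quad Controlled connectivity, Lie foliation, holonomy group, compactly generated pseudogroup
\end{abstract}

\section{Introduction}

The invariants of Bieri, Neumann and Strebel \cite{binest} and of Bieri and Renz \cite{bieren} measure how connected a group looks over a half line. Bieri and Geoghegan \cite{biegeo} recast them as conditions $CC^j$, called controlled $j$-connectivity, on an isometric action. For the action on $\R$ defined by a closed 1-form, Sch\"utz \cite{schuet} showed that these conditions are the homotopical input needed to remove zeros of the form. The condition $CC^0$ removes zeros of index 1, and $CC^1$ makes the Whitney trick available. Together with the Novikov complex this gives Latour's criterion \cite{latour} for the existence of a nonsingular closed 1-form. In this paper we carry the idea from the line to a homogeneous space of a Lie group, where nonsingular closed 1-forms become Lie foliations.

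Let $G$ be a simply connected Lie group. Call a subgroup $\Gamma\subset G$ \emph{realizable} if there are a closed connected smooth manifold $M$, an epimorphism $\pi_1(M)\to\Gamma$ and an equivariant submersion $\tilde M\to G$. The fibers then define a Lie foliation of $M$ with holonomy group $\Gamma$. By Fedida \cite{fedida}, every Lie foliation of a closed manifold arises like this, and its holonomy pseudogroup is equivalent to the pseudogroup generated by $\Gamma$ on $G$. The leaves are dense exactly when $\Gamma$ is dense.

Haefliger \cite{haefps,haefco} observed that the holonomy pseudogroup of any foliation of a closed manifold has a finiteness property, which he called \emph{compact generation}, and he asked for the converse. For Lie foliations his realization problem reads as follows; see also Ghys \cite{ghysap} and Meigniez \cite{meigso}.
\begin{quote}
\emph{Is every compactly generated dense subgroup of a simply connected Lie group realizable?}
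\end{quote}
For compact $G$ a suspension gives a positive answer, and the nilpotent case was settled positively by Haefliger \cite{haefgr}. Meigniez \cite{meigso} studied solvable groups, where compact generation is related to the invariant of \cite{binest}, and realized many examples. Later he found a compactly generated pseudogroup on the line which is not realizable \cite{meigco}. That example rests on the dynamics of a Reeb component and is neither minimal nor Riemannian. To our knowledge the problem for Lie foliations has remained open.

Write $d(G)=\dim G/K$, where $K$ is a maximal compact subgroup. Compact generation is the condition $CC^0$ over $G/K$, see Lemma \ref{cg}. Our first result answers Haefliger's question.

\begin{theo}\label{main1}
Let $k\geq2$ and let $F$ be the free group of rank $k+1$. The group $\R^k\times\SU(2)^k$ contains a dense subgroup isomorphic to $F^k$ which is compactly generated, and even $CC^{k-2}$, but not realizable.
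\end{theo}

So there are minimal, compactly generated pseudogroups of local isometries which are not the holonomy of a foliated closed manifold. Replacing compact generation by $CC^j$ for a fixed $j$ does not repair this. Up to compact factors we can say exactly which Lie groups admit a counterexample.

\begin{theo}\label{main2}
Let $G$ be a simply connected Lie group.
\begin{enumerate}
\item If $d(G)\leq1$, every compactly generated dense subgroup of $G$ is realizable.
\item If $d(G)\geq2$ and $G$ has a compactly generated dense subgroup, then there is a compact simply connected Lie group $C$ such that $G\times C$ has a compactly generated dense subgroup which is not realizable.
\end{enumerate}
\end{theo}

Part (1) is deduced from the following existence theorem, which holds for every $G$. Recall that a group is of type $F$ if it has a finite classifying space.

\begin{theo}\label{main3}
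Let $G$ be a simply connected Lie group, let $\pi$ be a group of type $F$ and let $\rho:\pi\to G$ be a homomorphism which is $CC^j$ for all $j$. Then $\rho(\pi)$ is realizable.
\end{theo}

This is a counterpart of Latour's theorem in arbitrary codimension. As in \cite{schuet}, controlled connectivity is used to push cells towards a prescribed level. Since we may choose the manifold, no torsion obstruction appears. The Whitney trick is replaced by a foliated form of Mather's mapping torus trick \cite{mather}. For fibrations over a compact base, a related smoothing theorem is due to Casson and Gottlieb \cite{casgot}. Our argument also gives a necessary and sufficient condition for realizability which involves no manifolds, see Theorem \ref{criterion}.

The obstruction behind Theorems \ref{main1} and \ref{main2} is a lower bound for the cohomological dimension of a holonomy group. A bound of this kind goes back to Ghys \cite{ghysho}, and we claim no novelty for it; Section \ref{secdim} proves the version we need. What is new is that compact generation does not imply the bound. For part (2) of Theorem \ref{main2} we combine the construction of Rips \cite{rips} with Agol's observation \cite{agolco} that right-angled Coxeter groups embed in compact Lie groups.

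All our counterexamples use a compact factor. We do not decide the problem for groups without one, in particular not for solvable $G$.

\subsection*{Notation}
Throughout, $G$ is a connected, simply connected Lie group and $K$ is a maximal compact subgroup. Then $K$ is connected and $Z=G/K$ is diffeomorphic to $\R^{d(G)}$. We fix a $G$-invariant Riemannian metric on $Z$, let $z_0$ be the base point and write $B(z,r)$ for closed balls. For $g\in G$ put $\|g\|=\dist(z_0,gz_0)$. This is a proper function with $\|g^{-1}\|=\|g\|$ and $\|gh\|\leq\|g\|+\|h\|$. Multiplying $G$ by a compact group does not change $Z$.

A homomorphism $\rho:\pi\to G$ makes $\pi$ act on $Z$, and equivariance always refers to this action. A \emph{$\pi$-cover} is a connected regular covering space with deck group $\pi$.

\section{Controlled connectivity}

Let $\rho:\pi\to G$ be a homomorphism, and let $\pi$ act freely and cocompactly on a $j$-connected CW-complex $\tilde X$. As $Z$ is contractible, there is an equivariant map $f:\tilde X\to Z$, called a \emph{control function}.

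\begin{defi}
The homomorphism $\rho$ is $CC^j$ if for every $r$ there is an $r'$ with the following property. For all $z\in Z$ and $-1\leq p\leq j$, every map $S^p\to f^{-1}B(z,r)$ extends to a map $D^{p+1}\to f^{-1}B(z,r')$. A subgroup of $G$ is $CC^j$ if its inclusion is.
\end{defi}

The condition does not depend on $\tilde X$ or $f$. The proof in \cite[\S2]{schuet} applies without change, as it only uses that equivariant maps and homotopies of cocompact complexes move the control function by a bounded amount.

For $j=0$ we may take a Cayley graph. Call a word in a finite generating set \emph{$r$-bounded} if $\|\rho(u)\|\leq r$ for each of its initial segments $u$. If $\rho$ has dense image, then translating one end of a path to the identity shows that $CC^0$ is equivalent to the following.
\begin{quote}
For every $r$ there is an $r'$ such that each $\gamma\in\pi$ with $\|\rho(\gamma)\|\leq r$ is represented by an $r'$-bounded word.
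\end{quote}
Passing to inverses, we may use final segments instead of initial ones.

\subsection*{Compact generation}
For a dense subgroup $\Gamma\subset G$, Haefliger's definition takes the following form. The group $\Gamma$ is \emph{compactly generated} if there are a nonempty relatively compact open set $U\subset G$ and a finite set $S\subset\Gamma$ with this property: whenever $x\in U$ and $\gamma x\in U$, we can write $\gamma=s_n\cdots s_1$ with $s_i\in S$ and $s_i\cdots s_1x\in U$ for all $i$. The next lemma is implicit in \cite{meigso}.

\begin{lem}\label{cg}
A dense subgroup $\Gamma\subset G$ is compactly generated if and only if it is finitely generated and $CC^0$.
\end{lem}
\begin{proof}
Let $U$ and $S$ be as above and fix $x\in U$. Given $r$, cover the compact set $\{gx\,|\,\|g\|\leq r\}$ by sets $\tau^{-1}U$, with $\tau$ in a finite set $T_r\subset\Gamma$. If $\|\gamma\|\leq r$, then $\tau\gamma x\in U$ for some $\tau\in T_r$. Hence $\gamma=\tau^{-1}s_n\cdots s_1$, where all $s_i\cdots s_1$ lie in the bounded set $Ux^{-1}$. Since $\Gamma$ is dense and $G$ is connected, $\Gamma$ is generated by its elements with $\|\gamma\|\leq1$, and therefore by $S\cup T_1$. Writing the finitely many elements of $T_r$ in these generators gives $CC^0$.

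Conversely, let $\Gamma$ be $CC^0$ with finite symmetric generating set $S$. Let $U$ be any nonempty relatively compact open set. If $x,\gamma x\in U$, then $\gamma$ lies in the bounded set $UU^{-1}$. So $\gamma=s_n\cdots s_1$, where all points $s_i\cdots s_1x$ lie in a compact set depending only on $U$. Cover this set by sets $\tau^{-1}U$, with $\tau$ in a finite set $T\subset\Gamma$ containing 1. Choose $\tau_i\in T$ with $\tau_is_i\cdots s_1x\in U$ and $\tau_0=\tau_n=1$. Then $\gamma$ is the product of the elements $\tau_is_i\tau_{i-1}^{-1}$, so the finite set $TST^{-1}$ has the required property.
\end{proof}

\subsection*{Changing the group}

\begin{lem}\label{change}
Let $\rho:\pi\to G$ be $CC^0$ with dense image.
\begin{enumerate}
\item The restriction of $\rho$ to a subgroup of finite index is $CC^0$ with dense image.
\item If $p:\pi'\to\pi$ is an epimorphism with finitely generated kernel, then $\rho\circ p$ is $CC^0$.
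\end{enumerate}
\end{lem}
\begin{proof}
A subgroup of finite index acts freely and cocompactly on the Cayley graph of $\pi$, so it is $CC^0$. The closure of its image has finite index in the connected group $G$ and hence equals $G$.

For (2), generate $\pi'$ by lifts of the generators of $\pi$ together with generators of the kernel. Given $\gamma\in\pi'$, lift an $r'$-bounded word for $p(\gamma)$ and append a word in the generators of the kernel. The result is again $r'$-bounded.
\end{proof}

Finitely many relations suffice to guarantee $CC^0$. For characters this follows from the $\Sigma^1$-criterion of \cite{binest}. In general we argue by lifting homotopies.

\begin{prop}\label{fpcover}
Let $\rho:\pi\to G$ be $CC^0$ with dense image. Then there are a finitely presented group $Q$ and an epimorphism $Q\to\pi$ whose composite with $\rho$ is $CC^0$.
\end{prop}
\begin{proof}
Let $S$ be a finite generating set of $\pi$. For each $s\in S$ fix a path from $z_0$ to $\rho(s)z_0$, and let $\ell$ bound the diameters of these paths. Choose $r_0$ such that all $\gamma$ with $\|\rho(\gamma)\|\leq3$ are represented by $r_0$-bounded words, and put $R=r_0+\ell+2$. Let $T$ be a finite set of words, including the empty word, such that each point of $B(z_0,R+\ell+1)$ is within distance 1 of some $\rho(\tau)z_0$ with $\tau\in T$.

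Consider all triples with $\tau,\tau'\in T$, $s\in S^{\pm1}\cup\{1\}$ and $\|\rho(\tau^{-1}s\tau')\|\leq3$. For each of them choose an $r_0$-bounded word $w(\tau,s,\tau')$ which equals $\tau^{-1}s\tau'$ in $\pi$. Let $Q$ be the group with generators $S$ and these finitely many relations. The chosen paths define a control function $f$ on its Cayley graph $Y$.

Let $\gamma,\gamma'$ be vertices of $Y$, and let $c:[0,1]\to Z$ be a path from $f(\gamma)$ to $f(\gamma')$. Say that $c$ is \emph{followed} if there is a path $p$ in $Y$ from $\gamma$ to $\gamma'$ with $\dist(fp(t),c(t))\leq R$ for all $t$.

\medskip\noindent
Claim: If $c$ is followed, and $c'$ has the same ends and satisfies $\dist(c(t),c'(t))\leq1$ for all $t$, then $c'$ is followed.

\medskip
Take a subdivision $0=t_0<\dots<t_n=1$ and let $\gamma_i$ be a vertex nearest to $p(t_i)$. If the subdivision is fine enough, then $s_i=\gamma_{i-1}^{-1}\gamma_i$ lies in $S^{\pm1}\cup\{1\}$, and each $c'([t_{i-1},t_i])$ has diameter at most 1. The point $f(\gamma_i)$ is within $R+\ell+1$ of $c'(t_i)$. So there are $\tau_i\in T$ with $f(\gamma_i\tau_i)$ within 1 of $c'(t_i)$, and we can take $\tau_0$ and $\tau_n$ empty.

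Consecutive points $f(\gamma_i\tau_i)$ are at most 3 apart. Therefore the word $w(\tau_{i-1},s_i,\tau_i)$ gives a path in $Y$ from $\gamma_{i-1}\tau_{i-1}$ to $\gamma_i\tau_i$. Its image under $f$ stays within $r_0+\ell+2=R$ of $c'(t)$ for all $t\in[t_{i-1},t_i]$. This proves the claim.

The image of any path from $\gamma$ to $\gamma'$ is followed. Since $Z$ is simply connected, finitely many applications of the claim show that a shortest geodesic from $f(\gamma)$ to $f(\gamma')$ is followed. So every element of $Q$ whose image in $G$ has norm at most $r$ is represented by an $(r+R)$-bounded word.
\end{proof}

\section{Relations between submersions and controlled connectivity}

It is convenient to work over $Z$ and to allow a kernel. We call a homomorphism $\rho:\pi\to G$ \emph{realizable} if some closed manifold $M$ has a $\pi$-cover $\hat M$ with an equivariant submersion $q:\hat M\to Z$.

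\begin{lem}\label{basic}
\begin{enumerate}
\item If $\rho=\rho'\circ p$ is realizable and $p$ is an epimorphism, then $\rho'$ is realizable.
\item A subgroup $\Gamma\subset G$ is realizable if and only if its inclusion is a realizable homomorphism.
\item An equivariant submersion $q:\hat M\to Z$ as above is a trivial fiber bundle with connected fiber.
\end{enumerate}
\end{lem}
\begin{proof}
For (1), divide $\hat M$ by the kernel of $p$.

For (2), an equivariant submersion $\tilde M\to G$ descends to the $\Gamma$-cover, and we compose it with $G\to Z$. Conversely, given $q$, the space $\{(x,g)\in\hat M\times G\,|\,q(x)=gz_0\}$ is a principal $K$-bundle over $\hat M$. It is connected, $\Gamma$ acts on it freely, properly and cocompactly, and its projection to $G$ is an equivariant submersion.

For (3), choose an invariant metric on $\hat M$ and call the orthogonal complement of $\ker dq$ horizontal. By compactness of $M$ there is a constant $a$ with $|v|\leq a\,|dq(v)|$ for all horizontal $v$. Since $\hat M$ is complete, all smooth paths in $Z$ have horizontal lifts. So $q$ is a fiber bundle. It is trivial because $Z$ is contractible, and the fiber is connected because $\hat M$ is.
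\end{proof}

Now let $X$ be a finite simplicial complex with a $\pi$-cover $\hat X$, and let $f:\hat X\to Z$ be equivariant. For $R>0$ put
\[P_R=\{(x,z)\in\hat X\times Z\,|\,\dist(f(x),z)\leq R\}.\]
The diagonal action of $\pi$ on $P_R$ is cocompact.

\begin{defi}
A \emph{contraction} of $\hat X$ is an equivariant map $c:P_R\to\hat X$, for some $R>0$, such that $\dist(fc(x,z),z)<R$ for all $(x,z)\in P_R$.
\end{defi}

We do not ask that $c$ be homotopic to the projection.

\begin{theo}\label{criterion}
A homomorphism $\rho:\pi\to G$ is realizable if and only if some $\pi$-cover of a finite complex admits a contraction.
\end{theo}
\begin{proof}
Suppose $q:\hat M\to Z$ realizes $\rho$. Take $X=M$ and $f=q$, and let $R$ be less than the injectivity radius of $Z$. Define $c(x,z)$ by transporting $x$ horizontally along the shortest geodesic from $q(x)$ to $z$. Then $qc(x,z)=z$, so $c$ is a contraction.

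Conversely, let $c$ be a contraction. We turn it into a self-embedding of a compact manifold which commutes with a submersion to $Z$, and then form a mapping torus.

\medskip\noindent
{\bf Step 1: Thickening}\quad
Embed $X$ in the open ball of radius $\frac12$ in some $\R^m$. Let $N$ be an open regular neighborhood of $X$ in this ball, with $\pi$-cover $\hat N$ and equivariant retraction $\kappa:\hat N\to\hat X$. For $y\in\hat N$ write $\bar y\in\R^m$ for its image in $N$. The map $y\mapsto\bar y$ provides local coordinates, in which we can add small vectors to points of $\hat N$. Put
\[O=\{(y,z)\in\hat N\times Z\,|\,\dist(f\kappa(y),z)<R\}.\]
This is a connected manifold on which $\pi$ acts freely and properly.

The map $(y,z)\mapsto(c(\kappa(y),z),z)$ sends $O$ into a cocompact subset of $O$. Using a partition of unity on $O/\pi$, approximate its first component by a smooth equivariant map $c':O\to\hat N$, so closely that the image of $(y,z)\mapsto(c'(y,z),z)$ still lies in a cocompact subset of $O$.

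Choose a compact submanifold $A_0\subset O/\pi$ of codimension 0 whose interior contains the image of this cocompact subset. Since $\pi$ is finitely generated, we can take $A_0$ so large that its preimage $\hat A_0\subset O$ is connected.

\medskip\noindent
{\bf Step 2: Construction of a self-embedding}\quad
Choose an embedding $\iota$ of $A_0$ in the open ball of radius $\frac12$ in some $\R^a$, and regard it as an invariant map on $\hat A_0$. Let $A=A_0\times D^m\times D^a$, with $\pi$-cover $\hat A=\hat A_0\times D^m\times D^a$. For small $\delta>0$ define
\[\hat\Phi(y,z,v,w)=\big(c'(y,z)+\delta v,\ z,\ \bar y,\ \iota(y,z)+\delta w\big).\]
This is an equivariant map from $\hat A$ to its interior, and it preserves the coordinate $z$. Its differential is invertible, since we can solve for $z$, $y$, $v$ and $w$ in this order.

We check that the induced map $\Phi:A\to A$ is injective if $\delta$ is small. Suppose two points have the same image. Their values under $\iota$ differ by at most $2\delta$. So they have lifts $(y,z,v,w)$ and $(y',z',v',w')$ for which $(y,z)$ and $(y',z')$ are close, uniformly as $\delta\to0$. The points $(c'(y,z)+\delta v,z)$ and $(c'(y',z')+\delta v',z')$ of $\hat A_0$ are then close and lie in one orbit. The action is free and cocompact, so they are equal. Thus $z=z'$. Also $\bar y=\bar y'$, and hence $y=y'$. It follows that $v=v'$ and $w=w'$.

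Shrink $A$ slightly and round its corners. Now $A$ is a compact manifold with smooth boundary, and $\Phi$ is an embedding of a neighborhood of $A$ with $\Phi(A)\subset\operatorname{int}A$.

\medskip\noindent
{\bf Step 3: The mapping torus}\quad
There is a smooth function $g$ on a neighborhood of $A$ such that
\[A=\{g\leq1\},\qquad\Phi(A)=\{g\leq0\},\qquad g\circ\Phi=g-1\ \mbox{ near }\partial A.\]
To get it, start with a collar coordinate near $\partial A$, transport it by $\Phi$ to a neighborhood of $\Phi(\partial A)$, and extend. Let $W$ be the quotient of
\[\{(p,t)\in A\times[0,1]\,|\,t\geq g(p)\}\]
by the identifications $(p,1)\sim(\Phi(p),0)$. The slice $t=1$ is $A$ and the slice $t=0$ is $\Phi(A)$, so $W$ is a compact smooth manifold. Its boundary is the image of the graph of $g$, which is smooth along the seam because $g\circ\Phi=g-1$ there. The vector field $\partial/\partial t$ is defined on all of $W$ and is transverse to $\partial W$.

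The same construction applied to $\hat A$ and $\hat\Phi$ gives a $\pi$-cover $\hat W$ of $W$. Since $\hat\Phi$ preserves $z$, this coordinate defines an equivariant submersion $\hat W\to Z$ which is constant along the flowlines of $\partial/\partial t$. Use these flowlines as a collar of $\partial W$, and let $M$ be the double of $W$. The submersion does not depend on the collar coordinate, so it extends to an equivariant submersion from the double of $\hat W$ to $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $X$ be a finite simplicial classifying space for $\pi$, and let $f:\tilde X\to Z$ be a control function. Let $N$ be an open regular neighborhood of $X$ in some $\R^m$. Triangulate the manifold $(\tilde N\times Z)/\pi$ so finely that each lifted simplex projects to a set of diameter at most 1 in $Z$.

We construct an equivariant map $c:\tilde N\times Z\to\tilde X$ by induction over the skeleta, such that $\dist(fc(y,z),z)\leq r_p$ on the $p$-skeleton for suitable constants $r_p$. On the vertices this is possible by $CC^{-1}$. Assume $c$ is given on the $p$-skeleton. Let $\sigma$ be a $(p+1)$-simplex and let $z_\sigma$ be a point of its projection to $Z$. Then $c(\partial\sigma)\subset f^{-1}B(z_\sigma,r_p+1)$. By $CC^p$ we can extend $c$ over $\sigma$ with values in $f^{-1}B(z_\sigma,r')$, where $r'$ depends only on $r_p$. Do this for one simplex in each orbit and put $r_{p+1}=\max\{r_p,r'+1\}$.

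The induction stops at $p=m+d(G)$. For $R>r_{m+d(G)}$ the restriction of $c$ to $P_R$ is a contraction. By Theorem \ref{criterion} and Lemma \ref{basic}, the subgroup $\rho(\pi)$ is realizable.
\end{proof}

\begin{exam}
Let $\pi$ be a torsion-free cocompact lattice in $G\times H$, where $H$ acts properly and cocompactly on a contractible locally finite simplicial complex $Y$. For instance, $H$ could be a semisimple $p$-adic group and $Y$ its building. The quotient $(Z\times Y)/\pi$ is a compact aspherical ANR, so $\pi$ is of type $F$ by West \cite{west}. For the control function $Z\times Y\to Z$, the preimage of a ball contracts inside the preimage of a larger ball. So the projection of $\pi$ to $G$ is $CC^j$ for all $j$, and its image is realizable. Compare the Lie foliations of Hector, Matsumoto and Meigniez \cite{hemame}, whose leaves have a Cantor set of ends.
\end{exam}

\section{Realization over the line}

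Over $\R$ the condition $CC^0$ can be improved to all degrees by changing the group.

\begin{prop}\label{line}
Let $\Gamma$ be finitely generated, and let $\chi:\Gamma\to\R$ be $CC^0$ with dense image. Then there are a group $\pi$ of type $F$ and an epimorphism $\pi\to\Gamma$ whose composite with $\chi$ is $CC^j$ for all $j$.
\end{prop}
\begin{proof}
Choose generators $t,s_1,\dots,s_n$ of $\Gamma$ with $\chi(t)>0$. We have $\chi(t^Ns_it^{-N})=\chi(s_i)$ for every integer $N$. So by $CC^0$ there is a constant $r_0$, independent of $N$ and $i$, such that all these elements are represented by $r_0$-bounded words. Fix $N$ so that $H=N\chi(t)$ exceeds $r_0$. Let $u_i$ and $v_i$ be $r_0$-bounded words for $t^Ns_it^{-N}$ and $t^{-N}s_it^N$ respectively. Let $X$ be the 2-complex of the presentation
\[\pi=\big\langle\,t,s_1,\dots,s_n\ \big|\ t^Ns_it^{-N}\,u_i^{-1}\,v_i\,t^{-N}s_i^{-1}t^N,\ \ i=1,\dots,n\,\big\rangle.\]
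The relators hold in $\Gamma$, so $\pi$ maps onto $\Gamma$. We write $\chi$ for the composite as well.

An \emph{$s$-edge} of $\tilde X$ is an edge labeled by some $s_i$. Its \emph{height} is the value of $\chi$ at its initial vertex. The boundary of a 2-cell based at $g\in\pi$ contains one $s$-edge of height $\chi(g)+H$, its \emph{top}, and one of height $\chi(g)-H$, its \emph{bottom}. All its other $s$-edges have height within $r_0$ of $\chi(g)$. Every $s$-edge is the top of exactly one 2-cell and the bottom of exactly one 2-cell.

For an interval $J=[a,b)$ let $\tilde X(J)$ be the subcomplex consisting of all vertices, all $t$-edges, the $s$-edges with height in $J$, and the 2-cells whose top and bottom have height in $J$. Assume $b-a\geq2H$ and put $\varepsilon=H-r_0$. Passing from $[a,b)$ to $[a,b+\varepsilon)$ adds the $s$-edges with height in $[b,b+\varepsilon)$, each with the 2-cell of which it is the top. All other edges of that 2-cell are already in $\tilde X(J)$. So the larger complex deformation retracts to $\tilde X(J)$. The same holds for $[a-\varepsilon,b)$, using bottoms. Hence
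\[\tilde X(J)\to\tilde X\ \mbox{ is a homotopy equivalence whenever }b-a\geq2H.\]
If $b-a=2H$, then $\tilde X(J)$ is a graph. So $\tilde X$ is contractible, and $\pi$ is of type $F$.

Let $f:\tilde X\to\R$ be a control function which equals $\chi$ on the vertices, and let $\ell$ bound the diameters of the images of cells. The set $f^{-1}([z-r,z+r])$ lies in the contractible complex $\tilde X(J)$, where
\[J=[z-r-\ell-H,\ z+r+\ell+H).\]
Delete from $\tilde X(J)$ all vertices whose value under $\chi$ is more than $2\ell$ away from $J$, together with the adjacent $t$-edges. Since $\chi(t)>0$, the deleted parts are rays, each attached at a single vertex. What remains is contractible, contains $f^{-1}([z-r,z+r])$, and is mapped by $f$ into the $3\ell$-neighborhood of $J$. This proves $CC^j$ for all $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(1)]
By Lemma \ref{cg}, a compactly generated dense subgroup $\Gamma$ is finitely generated and $CC^0$. If $d(G)=0$, then $Z$ is a point, and we apply Theorem \ref{main3} to a finitely generated free group mapping onto $\Gamma$. If $d(G)=1$, the connected group $G$ acts on $Z=\R$ by translations. This gives a character $\chi:\Gamma\to\R$ which is $CC^0$ with dense image. Now apply Proposition \ref{line} and Theorem \ref{main3}.
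\end{proof}

\section{The dimension of a holonomy group}\label{secdim}

The following bound, compare Ghys \cite{ghysho}, shows why Proposition \ref{line} cannot extend to higher dimensions. We write $\cd_\Q$ for rational cohomological dimension.

\begin{prop}\label{dimension}
If $\rho:\pi\to G$ is realizable and $\rho(\pi)$ is not discrete, then $\cd_\Q\pi>d(G)$.
\end{prop}
\begin{proof}
Put $d=d(G)$ and let $q:\hat M\to Z$ realize $\rho$. By Lemma \ref{basic}(3) we have $\hat M\cong L\times\R^d$, where $L$ is a connected manifold. If $L$ were compact, $q$ would be proper, $\pi$ would act properly on $Z$, and $\rho(\pi)$ would be discrete. So $L$ is not compact and $H^0_c(L;\Q)=0$. It follows that
\[H^i(M;\Q\pi)\cong H^i_c(\hat M;\Q)\cong H_c^{i-d}(L;\Q)=0\qquad\mbox{for }i\leq d.\]
As $M$ is a finite complex, its cohomology commutes with direct sums of coefficient modules. Therefore $H^i(M;P)=0$ for all $i\leq d$ and all projective $\Q\pi$-modules $P$.

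Suppose $\cd_\Q\pi\leq d$. Then there are exact sequences $0\to\Omega_{i+1}\to P_i\to\Omega_i\to0$ for $0\leq i<d$, where $\Omega_0=\Q$ and the modules $P_i$ and $\Omega_d$ are projective. The connecting homomorphisms are injective and give
\[\Q=H^0(M;\Omega_0)\hookrightarrow H^1(M;\Omega_1)\hookrightarrow\cdots\hookrightarrow H^d(M;\Omega_d)=0,\]
a contradiction.
\end{proof}

\section{Compactly generated groups which are not realizable}

\subsection*{Products of free groups}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $\psi:F\to\R^k$ be the abelianization $F\to\Z^{k+1}$ followed by a dense embedding of $\Z^{k+1}$ in $\R^k$. Let $\kappa:F\to\SU(2)$ be injective with dense image; a generic choice of $k+1$ elements gives such a map. Embed $\Gamma=F^k$ in $G=\R^k\times\SU(2)^k$ by
\[(u_1,\dots,u_k)\longmapsto\big(\psi(u_1)+\dots+\psi(u_k),\ \kappa(u_1),\dots,\kappa(u_k)\big).\]
Since $\SU(2)$ is perfect, the image of $[F,F]^k$ is dense in $0\times\SU(2)^k$. The projection of $\Gamma$ to $\R^k$ is dense as well, so $\Gamma$ is dense in $G$. We have $\cd_\Q\Gamma=k=d(G)$. By Proposition \ref{dimension} and Lemma \ref{basic}(2), $\Gamma$ is not realizable.

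Next we show that $\Gamma$ is compactly generated. It acts on $Z=\R^k$ through the sum of the abelianizations, $\Gamma\to\Z^{k+1}$. The map $\Z^{k+1}\to\R^k$ is $CC^0$, because a lattice point can be reached by an edge path which stays near the straight segment.

The kernel of $\Gamma\to\Z^{k+1}$ is finitely generated. To see this, let $s$ and $s'$ range over a basis of $F$. Consider the subgroup generated by the elements with $s$ in one coordinate and $s^{-1}$ in another, and the elements with $[s,s']$ in one coordinate, the remaining coordinates being trivial. As $k\geq2$, this subgroup projects onto each factor. So it contains all conjugates of the $[s,s']$, and hence $[F,F]^k$. Modulo $[F,F]^k$, the elements of the first kind generate the kernel. By Lemmas \ref{change}(2) and \ref{cg}, $\Gamma$ is compactly generated.

It remains to prove $CC^{k-2}$. By Meinert \cite{meiner}, a character of $F^k$ which is nonzero on all $k$ factors lies in $\Sigma^{k-1}(F^k)$. This applies to the composite of $\Gamma\to\R^k$ with any nonzero linear form. So the action on $\R^k$ is $CC^{k-2}$ over every end point. By Bieri and Geoghegan \cite[Th.H]{biegeo}, an action on $\R^k$ with this property is $CC^{k-2}$.
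\end{proof}

\begin{rema}
Compact generation together with the inequality $\cd_\Q\Gamma>d(G)$ is still not sufficient. Embed $\Gamma\times F^N$ in $G\times\SU(2)^N$, using $\kappa$ on the new factors. This subgroup is dense, has dimension $k+N$, and is compactly generated by Lemma \ref{change}(2). It is not realizable, by Lemma \ref{basic}(1) applied to its quotient $\Gamma$.
\end{rema}

\subsection*{Arbitrary Lie groups}

We need a version of the Rips construction inside compact groups.

\begin{lem}\label{ripslem}
For every finitely presented group $Q$ there is an epimorphism $E\to Q$ with finitely generated kernel such that $E$ is torsion-free and hyperbolic, $\cd E\leq2$, and a subgroup of finite index in $E$ embeds in some compact orthogonal group $\mathrm O(m)$.
\end{lem}
\begin{proof}
Rips \cite{rips} provides such an epimorphism from a torsion-free finitely presented $C'(1/6)$ group $E$. This group is hyperbolic and has an aspherical presentation complex. By Wise \cite{wise}, Agol \cite{agolvh} and Haglund and Wise \cite{hagwis}, a subgroup of finite index embeds in a finitely generated right-angled Artin group. By \cite{davjan} it also embeds in a finitely generated right-angled Coxeter group $W$.

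We recall Agol's argument \cite{agolco} that $W$ embeds in some $\mathrm O(m)$. Take a real vector space with basis $e_s$, indexed by the Coxeter generators. Define a symmetric form by $\beta(e_s,e_s)=1$, and for $s\neq s'$ by $\beta(e_s,e_{s'})=0$ if $s$ and $s'$ commute and $\beta(e_s,e_{s'})=-\lambda$ otherwise. The reflections in the $e_s$ define a representation of $W$ by matrices whose entries are integer polynomials in $\lambda$. For $\lambda=1$ it is the faithful geometric representation. Hence it is faithful for every transcendental $\lambda$. If $\lambda$ is also small, then $\beta$ is positive definite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(2)]
By Lemma \ref{cg} and Proposition \ref{fpcover} there is a finitely presented group $Q$ with a $CC^0$ homomorphism $Q\to G$ that has dense image. Let $E\to Q$ be as in Lemma \ref{ripslem}. By Lemma \ref{change} the composite $\rho:E\to G$ is $CC^0$ with dense image, and this persists in subgroups of finite index. So we may assume that $E$ is a dense subgroup of a compact connected Lie group $C_0$.

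A simply connected Lie group with $d(G)\geq2$ has no dense cyclic subgroup. Hence the torsion-free hyperbolic group $E$ is nonelementary, and it has no nontrivial abelian normal subgroup.

Let $N=\ker\rho$ and let $C_1$ be the identity component of the closure of $N$ in $C_0$. Then $C_1$ is normal in $C_0$. The group $N_1=N\cap C_1$ is normal in $E$, dense in $C_1$, and of finite index in $N$. Let $\mathfrak s$ be the commutator subalgebra of the Lie algebra of $C_1$, and let $\bar C$ be its adjoint group. This is a compact connected semisimple group, possibly trivial. Since $C_0$ is connected, the adjoint action gives a homomorphism $\kappa:C_0\to\bar C$. It maps $C_1$ onto $\bar C$, and its kernel meets $C_1$ in the center of $C_1$.

It follows that $N_1\cap\ker\kappa$ is an abelian normal subgroup of $E$, hence trivial. So $N\cap\ker\kappa$ is finite, and hence trivial as well. Thus
\[(\rho,\kappa):E\to G\times\bar C\]
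is injective. Its image is dense, because $\kappa(N)$ is dense in $\bar C$ and $\rho(E)$ is dense in $G$.

Let $C$ be the universal cover of $\bar C$, which is compact, and let $\Gamma\subset G\times C$ be the preimage of $E$. Then $\Gamma$ is dense and maps onto $E$ with finite kernel. By Lemma \ref{change}(2) it is $CC^0$, so it is compactly generated by Lemma \ref{cg}.

If $\Gamma$ were realizable, then by Lemma \ref{basic} so would be $\rho:E\to G$, since $G$ and $G\times C$ have the same space $Z$. Proposition \ref{dimension} would then give $2\geq\cd_\Q E>d(G)\geq2$, which is impossible.
\end{proof}

\begin{rema}
For groups with $d(G)=d\geq2$, Theorem \ref{main1} shows that $CC^{d-2}$ does not imply realizability. For $d=1$, Theorem \ref{main2} shows that $CC^{d-1}$ does. We do not know whether $CC^{d-1}$ suffices when $d\geq2$.
\end{rema}

\end{document}
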